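# Smooth $F$-split varieties without pluridifferential forms are separably rationally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a smooth projective globally $F$-split variety is separably rationally connected exactly when no positive tensor power of its cotangent bundle has a nonzero section. This is Mumford's criterion for $F$-split varieties, in every dimension and every positive characteristic. It confirms, for smooth varieties, an expectation of Jovinelly, Lehmann and Riedl. We also construct a smooth projective globally $F$-regular threefold with a nonzero $2$-form, which disproves a conjecture of the same authors.

## 1. Introduction

**The ground field $k$ is algebraically closed of characteristic $p>0$.** Let $X$ be a smooth projective variety of dimension $n\geq 1$. Positivity of its tangent bundle can be expressed through curves or through sheaves. In terms of curves, one may ask for:

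- **(src)** $X$ is *separably rationally connected*: $f^*T_X$ is ample for some $f\colon\mathbb P^1\to X$;
- **(free)** $f^*T_X$ is ample for some map $f$ from a smooth projective curve of any genus;
- **(rcc)** $X$ is *rationally chain connected*.

In terms of sheaves, one may ask for:

- **(plur)** $H^0(X,\Omega_X^{\otimes j})=0$ for all $j>0$;
- **(pos)** the first Chern class of every nonzero torsion-free quotient of $T_X$ is pseudo-effective and not numerically trivial;
- **(form)** $H^0(X,\Omega^i_X)=0$ for all $i>0$.

Condition (src) always implies (plur). In characteristic zero the converse is Mumford's conjecture. For globally $F$-regular $X$ the conditions are related as follows:

$$
\begin{array}{ccccc}
\text{(src)}&\Longrightarrow&\text{(free)}&\Longrightarrow&\text{(rcc)}\\[3pt]
\Uparrow{\scriptstyle\ \text{Theorem 1.1}}&&\Updownarrow{\scriptstyle\ \text{[JLR26a]}}&&\\[3pt]
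\text{(plur)}&\underset{\text{[JLR26a]}}{\Longleftrightarrow}&\text{(pos)}&\Longleftrightarrow&\text{(form)}
\end{array}
$$

Jovinelly, Lehmann and Riedl expect these equivalent conditions to produce very free *rational* curves [JLR26a, §1.1 and §6]. We prove this for smooth varieties, assuming only $F$-splitting.

**Theorem 1.1** (Theorem 5.4). **The criterion:** *A smooth projective globally $F$-split variety is separably rationally connected if and only if it satisfies* (plur).

They also conjecture that every smooth projective globally $F$-regular variety satisfies (plur) [JLR26a, Conjecture 5.3]. This is false, so the criterion is needed even in that class.

**Theorem 1.2** (Example 5.6). **The counterexample:** *For $p=2$ there is a smooth projective globally $F$-regular threefold $X$ with $H^0(X,\Omega^2_X)\neq0$. In particular, $X$ is not separably rationally connected.*

**Corollary 1.3** (Corollary 5.5). *A smooth projective globally $F$-regular variety is separably rationally connected if and only if it satisfies* (form). *In particular, every smooth $F$-split Fano complete intersection in projective space is separably rationally connected.*

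Lehmann and Tanimoto conjecture that smooth globally $F$-regular Fano varieties are separably rationally connected [LT26, §3.2]. Our threefold is not Fano, so that conjecture remains open. By Corollary 1.3 it is equivalent to a positive answer to the following.

**Question 1.4.** Does every smooth $F$-split Fano variety satisfy (form)?

### 1.1. Outline of the argument

Since generic smoothness fails, we have no free rational curve to start from. Dimension estimates take its place.

In Section 3 we show that covering families of rational curves on an $F$-split variety have the expected dimension. A splitting gives a logarithmic top form. Its pullback to an inseparable family vanishes, but it can be divided by a power of $p$ in Milnor $K$-theory. The resulting bound lets us smooth unions of curves that meet at general points.

In Section 4 we show that, under (plur), the tangent directions of these curves span $T_X$. A priori the curves lie in the fibres of a rational map and lift to a purely inseparable cover of the fibre. We find a model of that cover on which they again have the expected dimension. From it we construct new curves, which force both the map and the cover to be trivial.

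In Section 5 we start from a curve with generic jets of high order and repeatedly attach a fixed curve. Each smoothing can be prescribed to high precision near the attached curve. Suitable choices push the splitting type of $\Omega_X$ down until it is negative.

### 1.2. Earlier work

Globally $F$-regular threefolds were studied for $p\geq11$ in [GLPSTZ15]. That paper obtains (src) for smooth ones with a Mori contraction to a curve or a surface. Rational chain connectedness in all dimensions is proved in [JLR26a], whose slope estimates we use throughout. Fano complete intersections satisfy (src) when they are general [CZ14], or of index at least two with $p$ larger than the degrees [STZ18]. A smooth Fano variety need not contain a free rational curve [WW26].

Several techniques below have precedents.

- Frobenius-fixed classes of top degree were used against inseparable families of rational curves in [PZ20], which contains the case $K_X\equiv0$ of Corollary 3.3.
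- Smoothing of combs is due to [KMM92].
- Purely inseparable modifications adapted to free rational curves appear in [She10].
- Estimate (4.3) is a truncated form of the change of variables of [DL99].
- Proposition 4.6 follows the principle of [RS09] that $R$-equivalence of arcs yields weak approximation.
- The $2$-form in Example 5.6 comes from Kollár's construction [Kol95], in the borderline case used in [Tot16]. The threefold is an inseparable analogue of a special Artin–Mumford double solid [AM72].

## 2. Preliminaries

### 2.1. Conventions

We fix an algebraically closed field $\mathbf U$ of infinite transcendence degree over $k$, and enlarge it when needed. A $\mathbf U$-point of a variety $W$ is *generic* if it lies over the generic point. Any two generic points are conjugate under automorphisms of $\mathbf U$.

A *covering curve* is a nonconstant map $\mathbb P^1_{\mathbf U}\to W$ through a generic point. We write $J_NW$ for the scheme of jets modulo $z^N$. A curve has *generic $N$-jets* if its jet at some point is generic in $J_NW$. The same then holds at every point transcendental over its field of definition, and for every curve specializing to it.

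The letter $\mathfrak o$ denotes a discrete valuation ring finite over $\mathbf U[[t]]$, which we replace by finite extensions without comment. A bar denotes reduction modulo its maximal ideal.

### 2.2. Deformations of sections

Let $\Lambda$ be a complete regular local ring with residue field $\mathbf U$. Let $\mathscr C/\Lambda$ be a flat projective family of nodal curves, and let $\mathscr X\to\mathscr C$ be smooth of finite type, possibly not separated. For a section $f$ over the closed fibre, let $h^i$ and $\chi$ refer to $f^*T_{\mathscr X/\mathscr C}$. We say that $f$ has *expected dimension* if the space of sections over the closed fibre has dimension $\chi$ at $f$.

**Lemma 2.1.** *The deformation ring of $f$ over $\Lambda$ has dimension at least $\dim\Lambda+\chi$. For this it suffices that $\mathscr X$ be given compatibly over the infinitesimal neighbourhoods of the closed fibre. If $\Lambda=\mathfrak o$ and $f$ has expected dimension, then $f$ lifts after a finite extension of $\mathfrak o$, and the generic fibre of the lift has expected dimension.*

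*Proof.* The ring is a quotient of a power series ring in $h^0$ variables by $h^1$ equations [Kol96, I.2 and II.1.7]. Sections form an algebraic space locally of finite type [HR19]. Under the last hypothesis no component through $f$ lies in the closed fibre, and fibre dimension is upper semicontinuous. ∎

Suppose a section $y=y_0$ is given over a Cartier divisor $G=\{g=0\}\subset\mathscr C$, in relative étale coordinates $y$. The *dilatation* along it is the smooth $\mathscr C$-scheme with coordinates $(y-y_0)/g$. Its relative tangent bundle is twisted by $-G$. Thus Lemma 2.1 also applies to curves with prescribed points or jets.

### 2.3. Slopes

Slopes are taken with respect to nef curve classes. Covers are finite and normal.

**Theorem 2.2** ([JLR26a, §3], [JLR26b, §5], [JLR25, Theorem 1.7]).

1. *If $X$ is $F$-split, then $K_{Y/X}$ is effective for every purely inseparable cover $Y\to X$, and every quotient of $T_X$ has pseudo-effective first Chern class.*
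2. *Let $Y$ be normal and projective, with $K_{Y'/Y}$ effective for all purely inseparable covers $Y'\to Y$. Then semistable sheaves on $Y$ are strongly semistable. Hence semistability is preserved by Frobenius pullback, tensor products, and symmetric and exterior powers.*
3. *If $X$ satisfies* (pos), *then there is a smooth projective curve $C$ with points $c,c'$ such that evaluation $\operatorname{Hom}(C,X)\to X\times X$ is dominant.*

We also use Ekedahl's correspondence, as recalled in [JLR26a, §2]. A $p$-closed foliation $\mathscr P\subset T_X$ corresponds to a height one cover $g\colon Y\to X$. In codimension one, $F^*T_{Y/X}\simeq g^*(T_X/\mathscr P)$ and $K_{Y/X}\sim(p-1)c_1(T_{Y/X})$.

For a nef class $\alpha$, let $Q_\alpha$ be the quotient of $T_X$ by the positive part of its Harder–Narasimhan filtration.

**Lemma 2.3.** *Let $X$ be $F$-split and satisfy* (plur).

1. *If $Q_\alpha\ne0$, then a positive multiple of $c_1(Q_\alpha)$ is a nonzero effective divisor. In particular, $X$ satisfies* (pos).
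2. *No nontrivial purely inseparable cover $Y\to X$ has $K_{Y/X}\sim0$.*

*Proof.* (1) By comparison of slopes, the positive part is closed under brackets and $p$-th powers. So a multiple of $c_1(Q_\alpha)$ is effective. If it were zero, a power of $\det Q_\alpha^\vee\subset\Omega_X^{\operatorname{rk}Q_\alpha}$ would contradict (plur). For $\alpha=H^{n-1}$ with $H$ ample we get $Q_\alpha=0$, which gives (pos).

(2) Suppose $K_{Y/X}\sim 0$, so that Theorem 2.2(2) applies to $Y$. We measure slopes by $H^{n-1}$. Let $Y_j$ be the normalization of $X$ in $k(X)\,k(Y)^{p^j}$, and let $Y_m$ be the last of these different from $X$. By (1), $T_{Y_m/X}$ has positive degree.

Frobenius embeds the pullback of $T_{Y_{j+1}/X}$ into $F^*T_{Y_j/X}$. Hence the positive part $\mathscr G$ of $T_{Y/X}$ is nonzero. It is a $p$-closed foliation, again by slopes. The intermediate cover $Y/\mathscr G\to X$ then has relative canonical divisor of negative degree, contradicting Theorem 2.2(1). ∎

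## 3. Logarithmic forms and covering families

For a field $K$ of characteristic $p$, the map $\operatorname{dlog}$ identifies $K^M_i(K)/p$ with the Cartier-fixed closed forms in $\Omega^i_K$ [BK86, Theorem 2.1]. Moreover, $K_i^M(K)$ has no $p$-torsion [Izh91]. Let $v_K(a)\in\mathbb N\cup\{\infty\}$ be the exponent of the largest power of $p$ dividing $a\in K_i^M(K)$.

**Lemma 3.1.** *Let $K\subset K'$ be finitely generated over $k$, with $\operatorname{trdeg}_kK=n$. There is $e\ge0$ such that $v_{K'}(a)=v_K(a)+e$ for all $a\in K_n^M(K)$.*

*Proof.* For a separable extension, forms pull back injectively, so $e=0$. For a purely inseparable extension of degree $p$, top forms pull back to zero. Thus $a=pa'$ in $K_n^M(K')$, and the norm of $a'$ is $a$. This gives $e=1$. The lemma follows for finite extensions.

In general put $\rho=\operatorname{trdeg}_KK'$. For a transcendence basis $w=(w_1,\dots,w_\rho)$, let $e_w$ be the constant of $K(w)\subset K'$. If $v_K(a)=0$, then
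$$v_{K'}(a)\le v_{K'}(a\cdot\{w_1,\dots,w_\rho\})=e_w.$$
Among such $a$, choose $a_0$ with $e=v_{K'}(a_0)$ minimal. Then choose $w_i\in K'^*$ with
$$\operatorname{dlog}(a_0/p^e)\wedge\operatorname{dlog}w_1\wedge\dots\wedge\operatorname{dlog}w_\rho\neq0.$$
The $w_i$ form a transcendence basis, since otherwise $K^M_{n+\rho}(K(w))$ would be $p$-divisible. So $e_w=e$, and $v_{K'}(a)=e$ whenever $v_K(a)=0$. ∎

We obtain an injective $\mathbb F_p$-linear map
$$\omega=\operatorname{dlog}a\longmapsto\omega^\natural=\operatorname{dlog}(a/p^e)\in\Omega^n_{K'}.$$
It is compatible with finite separable extensions of $K$ and $K'$.

**Proposition 3.2.** *Let $X$ be $F$-split, and let $u\colon W\to X$ be dominant with $W$ a smooth variety. There is a nonzero section $\tau$ of $\Omega^n_W\otimes u^*\omega_X^{-1}$ with $\tau\wedge u^*dy=0$ for all $y\in k(X)$. It depends only on the splitting and on the extension $k(X)\subset k(W)$.*

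*Proof.* Write the splitting locally as $g\cdot(dx_1\wedge\dots\wedge dx_n)^{1-p}$. Adjoin $h=g^{1/(p-1)}$ to both function fields. The form $\omega=h^{-1}dx_1\wedge\dots\wedge dx_n$ is fixed by the Cartier operator, because the splitting sends $1$ to $1$. The element $\tau=\omega^\natural\otimes\omega^{-1}$ is nonzero and Galois invariant, so it is a rational section on $W$.

Write $\omega=\operatorname{dlog}a$. The group $K^M_{n+1}(k(X)(h))$ is $p$-divisible, so $p^{e+1}$ divides $a\cdot\{y\}$. This gives $\tau\wedge u^*dy=0$.

It remains to show that $h\omega^\natural$ is regular along every prime divisor $G\subset W$. Choose the coordinates at the image $x$ of the generic point of $G$. The form $\omega^\natural$ has at most logarithmic poles, and adjoining $h$ is tame. If $g(x)=0$, then $h\omega^\natural$ therefore lies in $\Omega^n_W(\log G)(-G)\subset\Omega_W^n$.

If $g(x)\ne0$, then $\omega$ is regular on an étale neighbourhood of $x$. There we may take $a$ to be a sum of symbols of units [Ill79, 0.2.4.2]. Its tame symbol along $G$ is zero. By torsion-freeness the tame symbol of $a/p^e$ is zero too. So $\omega^\natural$ has no residue and is regular. ∎

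**Corollary 3.3.** *If $X$ is $F$-split, then $\operatorname{Hom}(\mathbb P^1,X)$ has the expected dimension $-K_X\cdot f+n$ at every covering curve $f$.*

*Proof.* Let $M$ be a smooth dense open subset of a reduced component with dominant evaluation $u\colon W=M\times\mathbb P^1\to X$. Put $\rho=\dim M+1-n$. For general $f\in M$ set
$$\mathscr K=\ker\big((T_fM\otimes\mathscr O)\oplus T_{\mathbb P^1}\to f^*T_X\big)=\bigoplus\mathscr O(c_i).$$
Since $T_fM$ injects into $H^0(f^*T_X)$, we have $h^0(\mathscr K)\le3$. Hence any sum of $\rho$ of the $c_i$ is at most $3-\rho$.

Identify $\Omega_W^n$ with $\bigwedge^\rho T_W\otimes\omega_W$. Then $\tau$ is killed by contraction with $u^*\Omega_X$. So it restricts to a nonzero section of $\bigwedge^\rho\mathscr K\otimes\mathscr O(-K_X\cdot f-2)$. This gives $\dim M\le-K_X\cdot f+n$. The opposite inequality is Lemma 2.1. ∎

In particular, a curve with a prescribed *generic* point or jet has expected dimension.

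## 4. Tangent directions of rational curves

In this section $X$ is $F$-split and satisfies (plur). By Lemma 2.3 and the Miyaoka–Mori theorem, $X$ is uniruled.

### 4.1. Stars

Fix distinct $z_1,\dots,z_m\in k^*$. Let $\mathscr S$ be the blow-up of $\mathbb P^1_{\mathfrak o}$ along the ideals $(z-z_j,t)$. Its closed fibre has a main component and $m$ *teeth*, with coordinates $w=(z-z_j)/t$.

**Lemma 4.1.** *Let $x$ be a generic point of a smooth variety $W$. Let $R_1,\dots,R_m$ be curves of expected dimension with $R_j(\infty)=x$. There is a morphism $f\colon\mathscr S\to W$ with $f(0)=x$ that contracts the main component and equals $R_j$ on the $j$-th tooth.*

*Proof.* The space of such maps on the closed fibre is the product of the spaces of curves through $x$. It has the expected dimension, so Lemma 2.1 applies. ∎

We call $f$, or its generic fibre, a *star*. Let $y$ be a function regular at $x$, and let $b_j$ be the sum of the principal parts of $y\circ f$ at the poles that specialize to the $j$-th tooth. Expanding at the nodes gives
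$$
y\circ f=c+\sum_jb_j,\qquad b_j=\sum_{i\ge1}b_{ji}\Big(\frac t{z-z_j}\Big)^i. \tag{4.1}
$$
Here $c,b_{ji}\in\mathfrak o$ and $y\circ R_j=\bar c+\sum_i\bar b_{ji}w^{-i}$. Let $v_j\in T_xW$ be the tangent vector of $R_j$ at $\infty$. Up to an additive constant, $(y\circ f)/t$ therefore reduces to
$$
\sum_j\frac{v_j(y)}{z-z_j}. \tag{4.2}
$$

Suppose that the $v_j$ lie in a subspace $S$ and include $N$ disjoint bases of it. Rescale the coordinates on the teeth by independent transcendentals. By Vandermonde's determinant, the Taylor coefficients of orders $1,\dots,N$ of $\sum v_j/(z-z_j)$, at any point of $k\setminus\{z_j\}$, form a generic point of $S^N$.

Consequently, if the $dy_i$ form a basis of $S^\vee$, the Taylor coefficients of orders $1,\dots,N$ of the $y_i\circ f$ at $0$ are algebraically independent over the field of $x$. Indeed, the lowest homogeneous part of a relation would survive reduction.

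### 4.2. A fibration and a cover

**Lemma 4.2.** *There is a dominant rational map $q\colon X\dashrightarrow Z$ to a projective variety that is constant on every covering curve. Its geometric generic fibre is irreducible, and two independent generic points of that fibre lie on a rational curve.*

*Proof.* For generic $x$, consider the subvarieties swept out by the components of the space of rational curves through $x$. Let $\Sigma_x$ be one of maximal dimension $r$. Let $y$ be generic in $\Sigma_x$, and let $y'$ be a generic point of any rational curve through $y$.

A star with two teeth at $y$ shows that $(x,y')$ is a specialization of a pair of points on one rational curve. Hence $\operatorname{trdeg}_kk(x,y')\le n+r$. The locus of $y'$ over $\overline{k(x)}$ thus has dimension at most $r$. It contains $y$, so it equals $\Sigma_x$.

Therefore $\Sigma_x$ contains every rational curve through $y$, and it is the unique largest subvariety swept out from $y$. By conjugation, $\Sigma_x$ is uniquely determined by $x$, and so it is defined over $k(x)^{\rm perf}$. Also $\Sigma_{y'}=\Sigma_y=\Sigma_x$. A Frobenius power of the Chow point of $\Sigma_x$ defines $q$. ∎

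Let $r>0$ be the dimension of the fibre. Put $\kappa_0=k(Z)^{\rm perf}$ and $\kappa=\overline{\kappa_0}$, and define
$$L=\{h\in k(X)^{\rm perf}: h\circ f\in\mathbf U(z)\text{ for every covering curve }f\}\supset\kappa_0\,k(X).$$

**Lemma 4.3.** *The field $L$ is finite over $\kappa_0\,k(X)$. Let $Y/\kappa_0$ be the normalization in $L$ of the closure of the generic fibre of $q$. Then covering curves lift to $Y$, and their tangent vectors at a generic point $x$ span $T_xY$.*

*Proof.* Let $H$ be ample on $X$, and let $d$ be the $H$-degree of curves sweeping out $\Sigma_x$. These curves lift to the normalization in any finite subextension of $L$, say of degree $\nu$. There, a nonzero section of $mH$ has multiplicity at most $md$ at $x$. Counting sections gives $\nu\,(H^r\cdot\Sigma_x)\le d^r$. So $L$ is finite.

Covering curves lift by definition. Stars lift as well, because $\mathscr S$ is normal.

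Suppose that the span $S\subset T_xY$ is proper. It suffices to find $g\in L\setminus L^p$ with $dg|_S=0$. Indeed, $g\circ f$ is then a $p$-th power for every covering curve $f$, so $g^{1/p}\in L$, which is absurd.

The space $S$ is defined over $L^{\rm perf}$. In étale coordinates it has equations
$$dy_l=\sum_{i\in I}a_{li}\,dy_i\qquad(l\notin I).$$
Take $e\geq 0$ minimal such that all $g_{li}=a_{li}^{p^e}$ lie in $L$. By §4.1 there is a covering curve along which the derivatives $y_i^{(j)}$, for $i\in I$ and $1\le j<p$, are algebraically independent over $L$.

If $e>0$, differentiate the identity $(y_l')^{p^e}=\sum_i g_{li}\,(y_i')^{p^e}$ along this curve. We get $\sum_idg_{li}(v)\,v_i^{p^e}=0$ for all $v\in S$. So every $dg_{li}$ vanishes on $S$, and by minimality some $g_{li}$ is not in $L^p$.

If $e=0$, let $\xi_i$ be the basis of $S$ dual to the $dy_i$, $i\in I$. Along the curve, $\partial_zh=\sum_i y_i'\,\xi_ih$ for $h\in L$. Expand the identity $\partial_z^ph=0$. The coefficient of $(y_i')^p$ is $\xi_i^ph$. For $i\ne j$, the coefficient of $y_j'\,y_i^{(p-1)}$ is $[\xi_i,\xi_j]h$. So $S$ is a $p$-closed foliation, and Jacobson's correspondence provides $g$. ∎

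### 4.3. Expected dimension on the cover

**Proposition 4.4.** *Let $R$ be a covering curve. There are a smooth quasi-projective variety $V$, a birational morphism $V\to Y_\kappa$ that is an isomorphism over the smooth locus, and a star $f$, such that:*

1. *one tooth of $f$ specializes to $R$, up to reparametrization and conjugation;*
2. *the generic fibre of $f$ lifts to $V$ and has generic $2$-jets there;*
3. *$K_V\cdot f=K_X\cdot f$, and $f$ has expected dimension on $V$.*

*Proof.* Choose a finite map $\pi\colon Y_\kappa\to\mathbb P^r$, étale outside a hypersurface $\Delta$. Fix a finite list of generic members of components of the space of curves through $x$. By Lemma 4.3 we may assume that their tangent vectors span $T_xY$, and we include one that specializes to $R$.

Choose the hyperplane at infinity so that none of these curves meets its intersection with $\Delta$. Let $y=(y_1,\dots,y_r)$ be the affine coordinates.

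The teeth $R_j$ of our star are independently rescaled copies of the listed curves. Put $d_j=\deg(\pi\circ R_j)$ and $D_j=-K_X\cdot R_j$. By Corollary 3.3, the field of definition of $\pi\circ R_j$ has transcendence degree $D_j+r$ over $\kappa$. Fix an integer $h>(r+1)\max d_j$, and use each listed curve more than $2h\deg\Delta\cdot\max d_j$ times.

The finitely many points where $f$ meets $\operatorname{Sing}Y$ define divisorial valuations of $\kappa(Y)$. Indeed, they are restrictions of divisorial valuations on the total space of a dominant family. Extract them by normalized blow-ups [KM98, Lemma 2.45], and let $V$ be the smooth locus of the result. This gives (1) and (2).

We need an estimate for jets. Suppose that $f^*K_{V/\mathbb P^r}$ has multiplicity $\epsilon\ge1$ at a point. We claim that the $2h$-jet of $\pi\circ f$ at that point has transcendence degree over $\kappa$ at most
$$
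2hr-1-\min(\epsilon,h). \tag{4.3}
$$
The jets in $J_{2h}V$ with contact order at least $\min(\epsilon,h)$ along the ramification divisor form a proper closed subset. It is stable under changes of order $z^h$. On such changes $\pi$ acts linearly, through its Jacobian matrix modulo $z^h$. By elementary divisors, the kernel has dimension at least $\min(\epsilon,h)$. This proves (4.3).

Now fix a tooth $R_j$. Let $p_1,\dots,p_s$ be the points of $f^*K_{V/\mathbb P^r}$ specializing to it, with multiplicities $\epsilon_i$. Then $s\le d_j\deg\Delta$, and no $p_i$ is a pole of $y\circ f$. We claim that
$$
J:=\sum_i\min(\epsilon_i,h)\le(r+1)d_j-D_j. \tag{4.4}
$$
For $s=0$ this holds because maps $\mathbb P^1\to\mathbb P^r$ of degree $d_j$ depend on $(r+1)d_j+r$ parameters.

For $s>0$, let $\mathcal L$ be the field generated over $\kappa$ by $t$, the $p_i$, the $2h$-jets of $y\circ f$ at the $p_i$, and the coefficients of the vector of rational functions $b_j$ in (4.1). The last of these depend on $(r+1)d_j$ parameters. By (4.3),
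$$\operatorname{trdeg}_\kappa\mathcal L\le1+2hsr-J+(r+1)d_j.$$

On the other hand, $\mathcal L$ contains the coefficients of the remainder of $y\circ f-b_j$ modulo $\prod_i(z-p_i)^{2h}$, written in powers of $z-z_j$. The constant term and the $b_{ji}$ reduce to the expansion of $y\circ R_j$. The other coefficients, divided by $t$, reduce to the Taylor coefficients of $\sum_{l\ne j}v_l(y)/(z-z_l)$ of orders $1,\dots,2hs-1$. By §4.1 these are algebraically independent over the field of $R_j$. Since the valuation is nontrivial on $\mathcal L$,
$$\operatorname{trdeg}_\kappa\mathcal L\ge1+(D_j+r)+r(2hs-1).$$
The two bounds give (4.4).

By the choice of $h$, (4.4) forces $\epsilon_i<h$ for all $i$. Summing over the teeth gives $-K_V\cdot f\ge-K_X\cdot f$. Curves on $V$ through $x$ inject into curves on $X$ through $x$. So Corollary 3.3 bounds the dimension of $\operatorname{Hom}(\mathbb P^1,V)$ at $f$ by $-K_X\cdot f+r$. Comparing with Lemma 2.1 proves (3). ∎

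**Lemma 4.5.** *For every $N$ and every generic point $x$ of $V$, there is a curve on $V$ whose $N$-jet at $0$ is constant equal to $x$, and which has expected dimension with that jet prescribed.*

*Proof.* Conjugates of the curve in Proposition 4.4 give curves through $x$ whose tangent vectors form a basis. Use $N$ copies of each as teeth. By Vandermonde's determinant we can rescale them so that
$$\sum_jv_jz_j^{-i-1}=0\qquad(1\le i<N).$$
These equations are linear and independent in the rescaling parameters. So near our point they have codimension $r(N-1)$ in the space of teeth.

Consider the space of maps $\mathscr S\to V$ with $f(0)=x$. The Taylor coefficients of $f$ at $0$ of orders $1,\dots,N-1$ vanish on its closed fibre. After division by $t$, they restrict to the above equations by (4.2). Their common zero locus thus has closed fibre of the expected dimension, and we conclude as in Lemma 2.1. ∎

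### 4.4. Reaching special points

**Proposition 4.6.** *Let $\kappa'\supset\kappa$ be algebraically closed, let $Y'$ be a smooth variety birational to $Y_{\kappa'}$, and let $b\in Y'(\kappa')$. Over an extension of $\kappa'$ there are a smooth scheme $\mathscr X\to\mathbb P^1$ and a section $f$ such that:*

1. *$\mathscr X$ and $Y'\times\mathbb P^1$ share a dense open subset containing $f(0)=(b,0)$;*
2. *$f$ passes through a generic point of $Y'$;*
3. *$f$ has expected dimension with $f(0)$ prescribed.*

*Proof.* Identify an affine neighbourhood $Y^\circ$ of $b$ with an open subset of
$$\{\Phi(y,u)=0,\ \Phi_u\ne0\}\subset\mathbb A^r\times\mathbb A^1.$$
Choose an arc centred at $b$ that passes through the generic point, and an independent generic point $x$. By Lemmas 4.2 and 4.3, after a finite base change of the arc, there is a rational curve $\varphi(w)$ over $\mathbf U((z))$ with $\varphi(0)=x$ and with $\varphi(\infty)$ equal to the arc.

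Put $A=\mathbf U[[t,z]]$, and substitute $w=t/z^a$ with $a\gg0$. We get a point $\delta=(y_\delta,u_\delta)$ of $Y^\circ$ over $\operatorname{Frac}A$. It is regular at the prime $(t)$ with value $x$, and at the prime $(z)$ with value $b$. Hence $\delta\in Y^\circ(A[1/J])$ for a distinguished polynomial $J\in\mathbf U[[t]][z]$ prime to $z$, of some degree $d>0$.

For $m\gg m'\gg0$, Taylor expansion gives
$$
\frac{\Phi(y_\delta+J^my',\,u_\delta+J^{m'}u')}{J^{m'}\Phi_u(y_\delta,u_\delta)}=u'+J\,P(y',u'),\qquad P\in A[y',u']. \tag{4.5}
$$
By Weierstrass division we may replace $y_\delta,u_\delta$ by elements of $\mathbf U[[t]][z][1/J]$ congruent to them modulo $zJ^MA$, with $M\gg0$. Then (4.5) keeps its form, with $P(0,0)\in zA$. Its coefficients are now regular on a Zariski neighbourhood of $\{J=0\}$ in $\mathbb P^1_{\mathbf U[[t]]}$.

Take the part of the hypersurface (4.5) where the derivative in $u'$ is nonzero. It is smooth over that neighbourhood. Glue it to $V\times\{J\ne0\}$ along a common open subset of $V$ and $Y^\circ$. The result is a smooth scheme over $\mathbb P^1_{\mathbf U[[t]]}$.

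Over $t=0$, near $x$, this scheme is the dilatation of $V\times\mathbb P^1$ along the constant $md$-jet. The point $y'=u'=z=0$ has generic fibre $(b,0)$. Over $t=0$, passing through it means having constant $(md+1)$-jet. Lemma 4.5 gives such a section of expected dimension, and Lemma 2.1 lifts it. The generic fibre has the required properties. ∎

### 4.5. Generic jets

**Theorem 4.7.** *For every $N$ there is a covering curve on $X$ with generic $N$-jets. Every closed point of $X$ lies on a covering curve.*

*Proof.* It suffices to show that $Z$ is a point and $Y=X$. The two claims then follow from Lemma 4.3 with §4.1, and from Proposition 4.6.

*Step 1: a rational curve over $Z$.* Suppose $\dim Z>0$. Let $x$ be generic and put $k_1=\overline{k(x)}$. By Theorem 2.2(3) there is a family $\varphi\colon C\times T\to X$ over a smooth $k_1$-curve $T$, such that $\varphi(c,\cdot)=x$ and $q\varphi(c',\cdot)$ is nonconstant.

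Resolve $q\varphi$ on $C\times\overline T$. By the rigidity lemma, some exceptional curve has a nonconstant map $\zeta\colon\mathbb P^1_{k_1}\to Z$ passing through the generic point $q(x)$. Let $s$ be a coordinate on it.

The valuation of this exceptional curve is trivial on $k(Z)$, and trivial or divisorial on $k(X)$. Its extension to $L$ therefore has a centre of codimension at most one on some normal model over $Y$. Since $\kappa_0$ is perfect, the centre is a smooth point.

After replacing $s$ by a $p$-power root, we obtain a smooth model $Y'$ of the base change of $Y$ along $\zeta$. It is defined over $k_1(s)$, maps to $X$, and has a rational point $\sigma$.

*Step 2: $Z$ is a point.* Apply Proposition 4.6 to $\sigma$. The resulting $\mathscr X$ and $f$ are defined over a finitely generated extension $K_2$ of $k_1(s)$. Taking a further root of $s$, we may assume that this extension is separable. By Néron smoothening [BLR90, §3.1], $Y'$ extends to a smooth $\mathscr X_0\to\mathbb P^1_{k_1}$ of which $\sigma$ is a section. Write $T_0=\sigma^*T_{\mathscr X_0/\mathbb P^1}$.

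Take $m>h^1(T_0)$ and distinct $s_1,\dots,s_m\in\mathbf U$ transcendental over $k_1$. By separability there are $k_1(s)$-embeddings $\iota_j\colon K_2\to\mathbf U[[s-s_j]]$. Let $\mathscr C$ be the blow-up of $\mathbb P^1_{\mathbf U[[t_1,\dots,t_m]]}$ along the ideals $(s-s_j,t_j)$.

Over each infinitesimal neighbourhood of the closed fibre we construct a smooth scheme. On the $j$-th tooth minus its node, pull back $\mathscr X$ by $\iota_j$ and $z=t_j/(s-s_j)$. Near the main component, pull back $\mathscr X_0$. These glue by Proposition 4.6(1). The section $\sigma$ and the copies of $f$ form a section over the closed fibre.

Let $\chi_1$ be the expected dimension in Proposition 4.6(3). The deformation ring of this section has dimension at least $m+\chi(T_0)+m\chi_1$. The locus $t_1=\dots=t_m=0$ has dimension at most $h^0(T_0)+m\chi_1$, which is smaller. So there is a deformation over a complete discrete valuation ring with some $t_j\ne0$.

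The rational maps from $\mathscr X_0$ and $\mathscr X$ to $X$ are given by line bundles with sections, which agree on the overlaps. Their pullbacks algebraize by Grothendieck's existence theorem. The component of the generic fibre that dominates the $s$-line thus maps to $X$. Its closure contains the $j$-th tooth, so it is a covering curve. On it $q$ equals $\zeta$, contradicting Lemma 4.2.

*Step 3: $Y=X$.* Now $Y\to X$ is a purely inseparable cover. Suppose that it is nontrivial. Proposition 3.2 gives a section $\tau$ of $\omega_{Y/X}$ on the smooth locus of $Y$. By Lemma 2.3(2), its zero divisor $B$ is not empty.

By Proposition 4.6, some covering curve $R$ meets $B$. The image of $B$ is a divisor in an open subset of $X$, so meeting it persists under deformation. Hence the star $f$ of Proposition 4.4 meets $B$. But $\tau$ is regular on $V$ by Proposition 3.2. Therefore $K_{V/X}\cdot f>0$, contradicting Proposition 4.4(3). ∎

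## 5. Very free rational curves

Until §5.3 we keep the assumptions of Section 4.

**Lemma 5.1.** *There is a covering curve $R$ whose class $\alpha$ satisfies $\mu_{\max,\alpha}(\Omega_X)<0$.*

*Proof.* Choose $R$ with $\operatorname{rk}Q_\alpha$ minimal, and suppose $Q_\alpha\ne0$. By Lemma 2.3 and Theorem 4.7 there is a covering curve $R'$ with $c_1(Q_\alpha)\cdot R'>0$. The class $\alpha'=\alpha+[R']$ is that of a star.

By Theorem 2.2(1), $Q_{\alpha'}$ has degree zero on both $\alpha$ and $R'$, and it is $\alpha$-semistable. It is therefore a proper torsion-free quotient of $Q_\alpha$, contradicting minimality. ∎

From now on slopes refer to this $\alpha$.

### 5.1. Discs

Put $K_\infty=\bigcup_Nk(J_NX)\subset\mathbf U$, and let $\gamma\in X(\mathbf U[[z]])$ be the generic arc. Arrange that $R(\infty)=\gamma(0)$. Choose $N_0\ge1$ with $H^1(R^*T_X(N_0-1))=0$.

Put $A=\mathfrak o[[z]]$ and $I=(z,t)$. Let $\mathscr D$ and $\mathscr S$ be the blow-ups of $\operatorname{Spec}A$ and of $\mathbb P^1_{\mathfrak o}$ along $I$, with exceptional divisor $E$.

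A *disc* is a morphism $\delta\colon\mathscr D\to X$ whose fibre over the closed point of $\mathfrak o$ consists of $\gamma$ and a conjugate of $R$. Hasse derivatives in $z$ define its jets on the punctured spectrum of $A$. The group $\operatorname{Aut}(\mathbf U/K_\infty)$ acts on discs.

A *smoothing* $f'$ of a covering curve $f$ is the generic fibre of a morphism $\mathscr S\to X$ whose closed fibre consists of a reparametrization of $f$ and a conjugate of $R$. Its class is $[f]+\alpha$.

**Lemma 5.2.**

1. *Let $\delta$ be a disc, let $N\ge N_0$, and let $f$ have the same $(N+1)$-jet at $0$ as $\gamma$. Then $f$ has a smoothing that agrees with $\delta$ on $NE$.*
2. *Let $B$ be a line bundle on $X$, and let $s$ be a section of $B^{\oplus \ell}$ on $J_cX$ whose zero locus has codimension at least two. There is a disc $\delta$ such that $s(\delta)$ has no zeros on the punctured spectrum of $A$.*

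*Proof.* (1) Dilate $X\times\mathscr S$ along $\delta|_{NE}$. Then $f$ and $\delta$ give a section over the closed fibre. On the main component it has expected dimension, because the prescribed jet is generic. On the tooth it is unobstructed, with smooth evaluation at the node, since $H^1(R^*T_X(N-1))=0$. Apply Lemma 2.1.

(2) By Theorem 4.7 there is a curve with the same $N_0$-jet as $\gamma$. By Corollary 3.3 and Lemma 2.1 it has a smoothing. Dilate $X\times\mathscr D$ along the restriction of this smoothing to $N_0E$. The arc $\gamma$ extends over the tooth to a section of the dilatation. By the choice of $N_0$ it deforms without obstruction over $\mathscr D$. This gives a disc $\delta$.

For the same reason $\delta$ has a deformation $\delta_a$ over $\mathfrak o[[a_1,\dots,a_\nu]]$ with any prescribed first-order terms in $H^0(\delta^*T_X(-N_0E))$. Take these terms to be $z^i\xi$ for $i<c$, where the $\xi$ generate $\delta^*T_X$ over $A[1/t]$. Then the map to $J_cX$ is submersive along the locus $a=0$, $t\ne0$.

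View $s(\delta_a)$ as a vector with entries in $A[[a]]$. It is nonzero on $\gamma$. So a common prime factor of its entries would be a Weierstrass polynomial in $z$. Such a factor has a zero with $a=0$ and $t\ne0$, which contradicts submersivity.

Hence $A[[a]]/(s(\delta_a))$ is a finite torsion module over $\mathfrak o[[a]]$. Choose values of $a$ in the maximal ideal of $\mathfrak o$ at which its annihilator does not vanish. ∎

### 5.2. Line subbundles under smoothing

Let $\mathscr E$ be a vector bundle on $X$ and $f'$ a smoothing of $f$. A line subbundle $P'\subset f'^*\mathscr E$ specializes on the main component to a line subbundle $P\subset f^*\mathscr E$.

Suppose first that $\mathscr E$ is a subbundle of $\mathscr O^m$. Then $P'$ is spanned by a primitive vector $v\in\mathfrak o[z]^m$ of degree $-\deg P'$. Writing $\bar v=z^jv_0$ with $v_0(0)\ne0$, we have
$$
\deg P'\le\deg P-j. \tag{5.1}
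$$
Every vector bundle is a twist of such a subbundle. So in general $\deg P'\le\deg P+c(\mathscr E)$, for a constant $c(\mathscr E)$.

**Proposition 5.3.** *Given $\mathscr E$, there are an integer $N$ and a function $\operatorname{depth}(P)\in\{0,\dots,\operatorname{rk}\mathscr E\}$, defined on line subbundles $P\subset f^*\mathscr E$ for curves $f$ with generic $N$-jets, with the following property. For every such pair $(f,P)$ there is a smoothing $f'$ such that every $P'$ specializing to $P$ satisfies $\operatorname{depth}(P')\le\operatorname{depth}(P)$. If equality holds, then*
$$\deg P'\le\deg P+\mu_{\max}(\mathscr E).$$

*Proof.* After twisting, assume that $\mathscr E\subset\mathscr O^m$ is a subbundle.

*Step 1: a disc attached to a subspace.* Let $\Gamma\subset\mathscr E\otimes K_\infty^{\rm perf}$ be a subspace of dimension $\rho>0$. Choose a power $Q=p^e$ and an integer $c$ such that the coordinatewise $Q$-th power $\Gamma^{(Q)}$ is defined over $k(J_cX)$.

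Since $\operatorname{Pic}J_cX=\operatorname{Pic}X$, the Plücker vector of $\Gamma^{(Q)}$ is a section $s$ of $\bigwedge^\rho F^{e*}\mathscr E\otimes B$ on $J_cX$ without divisorial zeros, for some $B\in\operatorname{Pic}X$. The direct image of $\mathscr O_{J_cX}$ is filtered by tensor products of symmetric powers of $\Omega_X$, which have $\mu_{\max}\le0$. By Theorem 2.2(2),
$$
-B\cdot\alpha\le\rho\,Q\,\mu_{\max}(\mathscr E). \tag{5.2}
$$

Choose $\delta$ for $s$ as in Lemma 5.2(2). Trivialize $\delta^*B$ on the punctured spectrum, so that $s(\delta)\in\bigwedge^\rho A^m$. The bundle $\delta^*B((B\cdot\alpha)E)$ is trivial on $\mathscr D$. Hence $\overline{s(\delta)}$ vanishes to order exactly $B\cdot\alpha$ at $z=0$.

The module $M=\{v\in A^m:v\wedge s(\delta)=0\}$ is reflexive, hence free. Since the entries of $s(\delta)$ have no common factor, $s(\delta)$ generates $\det M$. So
$$\overline M=\bigoplus_{i=1}^\rho z^{l_i}\,\mathbf U[[z]]\,\varepsilon_i,\qquad l_1\le\dots\le l_\rho,\qquad\sum l_i=B\cdot\alpha,$$
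where the $\varepsilon_i$ are part of a basis of $\mathbf U[[z]]^m$.

Let $\Pi$ be the hyperplane of $\Gamma^{(Q)}\otimes\mathbf U$ spanned by $\varepsilon_1(0),\dots,\varepsilon_{\rho-1}(0)$. The intersection of the conjugates of $\Pi$ under $\operatorname{Aut}(\mathbf U/K_\infty)$ is defined over $K_\infty^{\rm perf}$. We write it as $\Gamma'^{(Q)}\otimes\mathbf U$, with $\Gamma'\subsetneq\Gamma$.

*Step 2: the estimate.* Let $f'$ be a smoothing that agrees with $\delta$ on $N_1E$. Assume $P'\subset f'^*\Gamma$ and $P(0)^{(Q)}\not\subset\Pi$. We claim that $\deg P'\le\deg P+\mu_{\max}(\mathscr E)$, provided $N_1$ is large in terms of $\Gamma$ and $\delta$.

Embed $X$ in projective space. We can write $\delta$ and $f'$ in homogeneous coordinates $\mathbf x,\mathbf x'$ over $A$ with $\mathbf x'\equiv\mathbf x\bmod I^{N_1}$, because $H^0(\mathscr O_{N_1E})=A/I^{N_1}$. Up to a nonzero factor, the Plücker vector is a fixed polynomial expression $S(\mathbf x)$ in the Hasse derivatives of order less than $c$. Thus $S(\mathbf x')\equiv S(\mathbf x)\bmod I^{N_1-c}$.

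Let $v$ be as in (5.1). Then $v^{(Q)}\wedge S(\mathbf x')=0$. By the Artin–Rees lemma,
$$v^{(Q)}\in M+I^{N_1-c_1}A^m,$$
where $c_1$ depends only on $\Gamma$ and $\delta$. The constant is unaffected by extending $\mathfrak o$, since that is a flat base change.

Take $N_1>c_1+l_\rho$. If $Qj<l_\rho$, reduction gives $v_0(0)^{(Q)}\in\Pi$, which was excluded. So
$$j\ge\frac{l_\rho}Q\ge\frac{B\cdot\alpha}{\rho Q}\ge-\mu_{\max}(\mathscr E)$$
by (5.2). The claim follows from (5.1).

*Step 3: depth.* Put $\Gamma_0=\mathscr E\otimes K_\infty^{\rm perf}$ and $\Gamma_{i+1}=\Gamma_i'$, until the zero subspace is reached. Choose $N_1\ge N_0$ valid for all these subspaces and exceeding all their orders $c$. Put $N=N_1+1$.

Define $\operatorname{depth}(P)$ as the largest $i$ with $P\subset f^*\Gamma_i$. Containment is preserved under specialization, so depth cannot increase under smoothing.

Let $P$ have depth $i$. Move a generic point of $\mathbb P^1$ to $0$, and conjugate $(f,P)$ so that $f$ has the same $N$-jet as $\gamma$. Then $P(0)\not\subset\Gamma_{i+1}\otimes\mathbf U$. Hence $P(0)^{(Q)}$ avoids some conjugate of the hyperplane $\Pi$ attached to $\Gamma_i$. Apply Lemma 5.2(1) and Step 2 to the corresponding conjugate disc. ∎

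### 5.3. Main result

**Theorem 5.4.** *A smooth projective globally $F$-split variety $X$ is separably rationally connected if and only if $H^0(X,\Omega_X^{\otimes j})=0$ for all $j>0$.*

*Proof.* Necessity is [Kol96, IV.3.8]. Assume (plur), and write $\mu_{\max}(\Omega_X)=-c_0<0$ as in Lemma 5.1.

For a covering curve $f$, let $b(f)=(b_1\ge\dots\ge b_n)$ be the splitting type of $f^*\Omega_X$. Put $B_r(f)=b_1+\dots+b_r$. This is the largest degree of a line subbundle of $f^*\Omega^r_X$. By §5.2 there is a constant $c>0$ with $B_r(f')\le B_r(f)+c$ for all smoothings and all $r$.

*Step 1: an extremal splitting type.* Let $\mathcal B\subset\mathbb R^n$ be the set of limits of $b(f_\nu)/m_\nu$, where $f_\nu$ has generic $\nu$-jets, $m_\nu\to\infty$ and $[f_\nu]/m_\nu\to\alpha$. It is a closed subset of the hyperplane $\sum\beta_i=K_X\cdot\alpha$. It is nonempty, by Theorem 4.7 and repeated smoothing.

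Fix $T>n/c_0$. The function $\Psi(\beta)=\sum e^{T\beta_i}$ is proper on this hyperplane, so it has a minimum $\beta$ on $\mathcal B$. We show that $\beta_1<0$. Then $f_\nu$ is very free for large $\nu$. Since very freeness is an open condition, $X$ has a very free curve over $k$.

Put $S_r=\beta_1+\dots+\beta_r$. If $\beta'\in\mathcal B$ has all partial sums at most $S_r$, then $\beta'=\beta$, by Karamata's inequality and strict convexity. By compactness we get:

$(\ast)$ *an element of $\mathcal B$ whose partial sums are at most $S_r+O(\epsilon)$ tends to $\beta$ as $\epsilon\to0$.*

Put $w_r(\beta)=e^{T\beta_r}-e^{T\beta_{r+1}}$ for $r<n$, and $w_n(\beta)=e^{T\beta_n}$. Choose rational numbers $w'_r$ with $0<w_r'<w_r(\beta)$ if $w_r(\beta)>0$, and $w_r'=0$ otherwise. For a common denominator $\ell$, set
$$\mathscr E=\bigotimes_r(\Omega_X^r)^{\otimes\ell w_r'}.$$
Then $\mu_{\max}(\mathscr E)\le-c_0\,\ell\sum_r rw_r'$.

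*Step 2: iterated smoothing.* Fix a small $\epsilon>0$ and a sequence $(f_\nu,m_\nu)$ realizing $\beta$. Starting from $f_{\nu,0}=f_\nu$, construct curves $f_{\nu,j}$ for $j\le s_\nu=\lfloor\epsilon m_\nu\rfloor$ as follows. Choose line subbundles $P_r\subset f_{\nu,j}^*\Omega^r_X$ of maximal degree, and apply Proposition 5.3 to $P=\bigotimes P_r^{\otimes\ell w_r'}$.

For any choice of indices $j_\nu$, the limit points of $b(f_{\nu,j_\nu})/(m_\nu+j_\nu)$ lie in $\mathcal B$ and have partial sums at most $S_r+O(\epsilon)$. By $(\ast)$, for $\epsilon$ small and $\nu$ large, all the vectors $b(f_{\nu,j})/(m_\nu+j)$ are as close to $\beta$ as we wish.

Let $r<n$ with $w_r'>0$, so that $\beta_r>\beta_{r+1}$. Every line subbundle of $f_{\nu,j}^*\Omega^r_X$ other than $P_r$ has degree at most $B_r-(b_r-b_{r+1})$. If the next $P_r$ did not specialize to the current one, then $B_r$ would drop by a fixed positive multiple of $m_\nu$. The previous paragraph excludes this. So each $P$ specializes to its predecessor.

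The depth drops at most $\operatorname{rk}\mathscr E$ times. Passing to a subsequence, put
$$V_r=\lim_\nu\frac{B_r(f_{\nu,s_\nu})-B_r(f_\nu)}{s_\nu}.$$
Then $V_r\le c$, and Proposition 5.3 gives
$$
\sum_rw_r'V_r\le-c_0\sum_rrw_r'. \tag{5.3}
$$

*Step 3: first variation.* The final curves define an element $\beta'\in\mathcal B$ with partial sums $(S_r+\epsilon V_r)/(1+\epsilon)$. Since $\Psi$ is convex and $\Psi(\beta')\ge\Psi(\beta)$, we have $\nabla\Psi(\beta')\cdot(\beta'-\beta)\ge0$. Summation by parts turns this into
$$\sum_rw_r(\beta')(V_r-S_r)\ge0.$$
For small $\epsilon$ we have $w_r(\beta')\ge w_r'$. So (5.3) yields
$$\sum_rw_r(\beta')S_r\le-c_0\sum_rrw'_r+c\sum_r\big(w_r(\beta')-w_r'\big).$$
Let $\epsilon\to0$, and then let $w'_r\to w_r(\beta)$. We obtain
$$\sum_i\beta_ie^{T\beta_i}\le-c_0\sum_ie^{T\beta_i}.$$
Since $ue^{-Tu}\le1/T$ for $u\ge0$, the mean of the $\beta_i$ with weights $e^{T\beta_i}$ is at least $\beta_1-n/T$. Therefore $\beta_1\le n/T-c_0<0$. ∎

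**Corollary 5.5.** *A smooth projective globally $F$-regular variety satisfies* (src) *if and only if it satisfies* (form). *Every smooth $F$-split Fano complete intersection in projective space satisfies* (src).

*Proof.* On a globally $F$-regular variety, nef line bundles have no higher cohomology [Smi00]. So a numerically trivial line bundle has $h^0=\chi(\mathscr O_X)=1$, and it is trivial. A torsion-free quotient of $T_X$ of rank $i>0$ with numerically trivial determinant thus gives a nonzero $i$-form. Hence (form) implies (pos), which implies (plur) by [JLR26a, Theorem 1.3]. Now apply Theorem 5.4. Conversely, (src) implies (plur), and hence (form).

A smooth $F$-split Fano variety is globally $F$-regular [SS10, Theorem 3.9]. A smooth Fano complete intersection satisfies (form) by [SGA7, Exposé XI]. ∎

We end with the proof of Theorem 1.2.

**Example 5.6.** Let $p=2$, and view $\mathbb P^3$ as $\{x_1+\dots+x_5=0\}\subset\mathbb P^4$. Let $Z$ be its blow-up at the ten points where three coordinates vanish, with total exceptional divisor $E$. Put $\mathscr L=\mathscr O_Z(2H-E)$, so that $\omega_Z^{-1}=\mathscr L^2$.

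The quartics $m_i=\prod_{j\ne i}x_j$ are singular at the ten points, so they define sections of $\mathscr L^2$. Let $g=\sum m_i$, the elementary symmetric polynomial $e_4$. We take
$$\pi\colon X=\{w^2=g\}\longrightarrow Z$$
inside the total space of $\mathscr L$.

*$X$ is smooth.* We check that $dg$ vanishes nowhere on $Z$. Where $e_1=0$ we have $\partial_ig=e_3+e_2x_i+x_i^3$. At a critical point on $\mathbb P^3$ these five values agree, so all the $x_i$ are roots of one cubic $u^3+e_2u+\lambda$. Either one or three values occur an odd number of times.

- In the first case the point is $(0,a,a,b,b)$ up to order. Then $e_2=a^2+b^2$ and $\lambda=0$, so $ab^2=0$. This is one of the ten points.
- In the second case $\prod(u+x_i)=(u^3+e_2u+\lambda)(u^2+a^2)$, where $a$ is the triple value. The coefficient of $u^3$ gives $a=0$. The other two values are then equal, a contradiction.

By symmetry it remains to treat the exceptional divisor over $(0,0,0,1,1)$. Set $x_4=1$. Then $g=s_2+s_1s_2+s_1s_3$, where the $s_i$ are the elementary symmetric polynomials in $x_1,x_2,x_3$. In the chart $(x_1,x_2,x_3)=(t,ty,tz)$,
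$$g/t^2\equiv(y+z+yz)\big(1+t(1+y+z)\big)\pmod{t^2}.$$
On $t=0$, the derivatives in $y$ and $z$ vanish together only at $y=z=1$. There the derivative in $t$ equals $1$.

*$X$ has a $2$-form.* By adjunction $\omega_X=\pi^*\mathscr L^{-1}$. The derivation $\partial_w$ is tangent to $X$, so it embeds $\pi^*\mathscr L$ in $T_X$. Hence $H^0(\Omega^2_X)=H^0(T_X\otimes\omega_X)\ne0$.

*$Z$ is globally $F$-regular.* A section $m$ of $\omega_Z^{-1}$ defines a map $F_*\mathscr O_Z(\operatorname{div}m)\to\mathscr O_Z$. Its value at $1$ is the coefficient of $x_1x_2x_3x_4$ in $m$, after eliminating $x_5$ [BK05, §1.3]. This coefficient is $1$ for each $m_i$, and hence also for $g$.

Composing the five splittings $m_i$ gives a splitting of $\mathscr O_Z\to F^5_*\mathscr O_Z(D)$. The support of $D$ consists of $E$ and the strict transforms of the five coordinate planes. Its complement is smooth and affine. So $Z$ is globally $F$-regular by [SS10, Theorem 3.9].

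*$X$ is globally $F$-regular.* Sending $w$ to $g^{1/2}$ makes $\pi_*\mathscr O_X=\mathscr O_Z\oplus\mathscr L^{-1}w$ a subalgebra of $F_*\mathscr O_Z$. The Cartier operator gives
$$C\colon F_*\mathscr O_Z=F_*(\omega_Z\otimes\mathscr L^2)\longrightarrow\omega_Z\otimes\mathscr L=\mathscr L^{-1}.$$
Define $\psi\colon F_*\mathscr O_Z\to\pi_*\mathscr O_X$ by $\psi(a)=C(wa)+C(a)w$. Since $w^2=g$, we have $\psi(wa)=w\psi(a)$, so $\psi$ is $\mathscr O_X$-linear.

Moreover $C(w)=1$, because $g$ is a splitting, and $C(1)\in H^0(\mathscr L^{-1})=0$. Thus $\psi(1)=1$, and $\mathscr O_X$ is a direct summand of the structure sheaf of a finite globally $F$-regular cover. Splittings along divisors on that cover restrict to $\mathscr O_X$ and project back by $\psi$. Hence $X$ is globally $F$-regular.

The threefold is not Fano, since $\mathscr L$ has degree $-1$ on the strict transforms of the lines $x_i=x_j=0$. The products $X\times\mathbb P^{n-3}$ give counterexamples in every dimension $n\ge3$.

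## References

- [AM72] M. Artin, D. Mumford, *Some elementary examples of unirational varieties which are not rational*, Proc. London Math. Soc. 25 (1972).
- [BK86] S. Bloch, K. Kato, *$p$-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).
- [BK05] M. Brion, S. Kumar, *Frobenius splitting methods in geometry and representation theory*, Birkhäuser, 2005.
- [BLR90] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron models*, Springer, 1990.
- [CZ14] Q. Chen, Y. Zhu, *Very free curves on Fano complete intersections*, Algebr. Geom. 1 (2014).
- [DL99] J. Denef, F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).
- [GLPSTZ15] Y. Gongyo, Z. Li, Zs. Patakfalvi, K. Schwede, H. Tanaka, R. Zong, *On rational connectedness of globally $F$-regular threefolds*, Adv. Math. 280 (2015).
- [HR19] J. Hall, D. Rydh, *Coherent Tannaka duality and algebraicity of Hom-stacks*, Algebra Number Theory 13 (2019).
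- [Ill79] L. Illusie, *Complexe de de Rham–Witt et cohomologie cristalline*, Ann. Sci. ÉNS 12 (1979).
- [Izh91] O. Izhboldin, *On $p$-torsion in $K^M_*$ for fields of characteristic $p$*, Adv. Soviet Math. 4 (1991).
- [JLR25] E. Jovinelly, B. Lehmann, E. Riedl, *Free curves and fundamental groups*, preprint, 2025.
- [JLR26a] E. Jovinelly, B. Lehmann, E. Riedl, *Globally $F$-regular varieties are rationally chain connected*, arXiv:2611.25068.
- [JLR26b] E. Jovinelly, B. Lehmann, E. Riedl, *Slope stability for normal varieties*, arXiv:2611.24732.
- [Kol95] J. Kollár, *Nonrational hypersurfaces*, J. Amer. Math. Soc. 8 (1995).
- [Kol96] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
- [KMM92] J. Kollár, Y. Miyaoka, S. Mori, *Rationally connected varieties*, J. Algebraic Geom. 1 (1992).
- [KM98] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.
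- [LT26] B. Lehmann, S. Tanimoto, *Geometric Manin's conjecture in characteristic $p$*, arXiv:2601.09227.
- [PZ20] Zs. Patakfalvi, M. Zdanowicz, *Ordinary varieties with trivial canonical bundle are not uniruled*, arXiv preprint, 2020.
- [RS09] M. Roth, J. Starr, *Weak approximation and $R$-equivalence over function fields of curves*, preprint, 2009.
- [SGA7] P. Deligne, N. Katz, *Groupes de monodromie en géométrie algébrique II*, Lecture Notes in Math. 340, 1973.
- [She10] M. Shen, *Foliations and rational connectedness in positive characteristic*, J. Algebraic Geom. 19 (2010).
- [Smi00] K. E. Smith, *Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties*, Michigan Math. J. 48 (2000).
- [SS10] K. Schwede, K. E. Smith, *Globally $F$-regular and log Fano varieties*, Adv. Math. 224 (2010).
- [STZ18] J. Starr, Z. Tian, R. Zong, *Weak approximation for Fano complete intersections in positive characteristic*, arXiv:1811.02466.
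- [Tot16] B. Totaro, *Hypersurfaces that are not stably rational*, J. Amer. Math. Soc. 29 (2016).
- [WW26] J. Waldron, J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924.
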